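\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\wri}{writhe}
\DeclareMathOperator{\dist}{dist}

\title{Real Holomorphic Curves and Two Brake Orbits in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

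\begin{document}

\begin{abstract}
We prove that every compact star-shaped hypersurface in $\R^4$ that is invariant under complex conjugation carries at least two brake orbits. This is the four-dimensional case of the star-shaped version of Seifert's conjecture, with no convexity, pinching or nondegeneracy assumption. More precisely, if there are only finitely many brake orbits, then at least two of them are irrationally elliptic. We regard a brake orbit as a strongly invertible knot. As in real link Floer homology, we work with conjugation-invariant holomorphic curves and filter them by linking with this knot.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Seifert}, Seifert studied motions in a potential well that swing back and forth between two rest points, now called brake orbits. He found one when the well is an $n$-disk and suggested that there should always be $n$. The question makes sense for any Hamiltonian that is even in the momenta. In this form, it asks for $n$ brake orbits on every compact star-shaped hypersurface in $\C^n$ that is invariant under complex conjugation.

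Rabinowitz \cite{Rabinowitz} proved that there is always one, and Szulkin \cite{Szulkin} found $n$ under a pinching condition. On hypersurfaces that are convex and centrally symmetric, Long, Zhang and Zhu \cite{LZZ} found two, and Liu and Zhang \cite{LZ} later found $n$. For Hamiltonians of the form kinetic plus potential energy, multiplicity results were obtained by Giamb\`o, Giannoni and Piccione \cite{GGP,GGP2}. Frauenfelder and Kang \cite{FK} showed that an invariant dynamically convex hypersurface in $\C^2$ has two or infinitely many brake orbits. Kim, Kim and Kwon \cite{KKK} found $n$ under nondegeneracy and index assumptions. To our knowledge, the general star-shaped case has remained open even for $n=2$. Two closed orbits are known to exist in that case \cite{CH,GHHM}, but nothing in those proofs makes them symmetric.

In low-dimensional topology, symmetries of this kind are the subject of real gauge theory and real Floer theory. Tian and Wang \cite{TW} defined real Seiberg--Witten invariants, and Guth and Manolescu \cite{GM} defined real Heegaard Floer homology. Recently, Xiao \cite{Xiao} extended the latter to strongly invertible knots and links. Two features of that construction have counterparts here. First, only curves invariant under an anti-holomorphic involution are counted, so a base point on the fixed set gives a class $u$ of degree one whose square is the usual class $U$. Second, a strongly invertible knot equips these curves with a real Alexander grading, which records how they meet the knot.

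A brake orbit is a strongly invertible knot in $S^3$. In this paper, we use analogous features of holomorphic curves in a symplectization to settle the case $n=2$.

\begin{thm}\label{thm:two}
Let $Y\subset\C^2$ be a smooth compact star-shaped hypersurface that is invariant under complex conjugation. Then $Y$ carries at least two geometrically distinct brake orbits.
\end{thm}

The bound is attained by irrational ellipsoids. We deduce it from a stronger statement. Recall that a closed orbit is \emph{irrationally elliptic} if its linearized return map is conjugate to an irrational rotation.

\begin{thm}\label{thm:main}
Let $Y$ be as in Theorem~\ref{thm:two}. Either $Y$ carries infinitely many brake orbits, or at least two of its brake orbits are irrationally elliptic.
\end{thm}

Nothing is assumed about the other closed orbits, which may be degenerate and infinite in number. The main step is to show that finitely many brake orbits cannot all have rational rotation number. We stretch the neck of a real curve of large degree $d$ in $\CP^2$ along $Y$. The nonvanishing of a high power of $u$ produces about $d^2/2$ levels, each containing a real curve whose real part is homologically nontrivial. By the genus formula, these curves have $-\chi\le 2+o(1)$ on average. If the real part of such a curve is compact, it winds around the axis of the involution and must cross the strongly invertible knot. The linking filtration allows this only $O(d)$ times. The other curves have an end on a brake orbit, and we show that most of them then have $-\chi\ge 3$, which is a contradiction.

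\begin{rem}
We compare the argument with earlier work.
\begin{itemize}
\item We use invariant curves, as does \cite{Xiao}, but none of the homology groups defined there. The real curves come from real Seiberg--Witten theory and Taubes's theorem \cite{Taubes}, and no transversality for holomorphic curves is needed to produce them.
\item Averaging area and topology over a long sequence of $U$-curves is due to Cristofaro-Gardiner, Hutchings and Pomerleano \cite{CHP}; see also \cite{CP}. Closed curves of large degree were used in place of $U$-curves by Hutchings \cite{HutEl} and Prasad \cite{Prasad}.
\item Filtering by linking with a Reeb orbit is due to Hutchings \cite{HutCal}, and the pairing in Section~\ref{sec:linking} is a variant of Siefring's \cite{Sie2}.
\item Wrapped Floer homology was applied to brake orbits in \cite{KKK}. We need only its vanishing, which we combine with a theorem of Kesten \cite{Kesten}.
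\end{itemize}
We do not prove that the number of brake orbits is two or infinite, and we make no claim for $n\ge3$.
\end{rem}

\subsection{Organization}
Section~\ref{sec:setup} sets up real Reeb flows and real holomorphic curves. In Section~\ref{sec:existence}, we produce many real curves, and in Section~\ref{sec:linking}, we establish the properties of the linking filtration. The main theorems are proved in Section~\ref{sec:rotation}. Section~\ref{sec:examples} contains examples and applications.

\section{Real Reeb flows and real holomorphic curves}\label{sec:setup}

\subsection{Brake orbits}
Let $\tau$ be complex conjugation on $\C^2$ and let $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$. Star-shaped means that $Y$ bounds a domain containing the origin and is transverse to the radial vector field. Radial projection identifies $(Y,\lambda_0)$ with $(S^3,\lambda)$, where $\lambda=f\lambda_0$ for a positive $\tau$-invariant function $f$. We call contact forms of this kind \emph{real}, and give them the $C^\infty$ topology. The fixed set $\Lambda=S^3\cap\R^2$ is a Legendrian circle. Since $\tau^*\lambda=-\lambda$, the Reeb flow satisfies $\tau\varphi^t=\varphi^{-t}\tau$.

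\begin{defn}
A \emph{brake orbit} is a simple closed Reeb orbit that is preserved by $\tau$ as a set. A \emph{chord} is a Reeb trajectory of positive length with both ends on $\Lambda$.
\end{defn}

The involution reverses the orientation of a brake orbit, so the orbit meets $\Lambda$ in exactly two points, half a period apart. Conversely, a simple closed orbit meeting $\Lambda$ is a brake orbit. If $x$ and $\varphi^t(x)$ lie on $\Lambda$, then $\varphi^{-t}(x)=\varphi^t(x)$, so every chord runs along a brake orbit.

\begin{convention}\label{conv}
We fix the following notation.
\begin{itemize}
\item The contact structure $\xi$ has the global frame $(e,ie)$, where $e(z)=(-\bar z_2,\bar z_1)$. In this frame $d\tau=\operatorname{diag}(1,-1)$, and $e$ is tangent to $\Lambda$ along $\Lambda$.
\item The action, or period, of a closed orbit $\gamma$ is $\cA(\gamma)$. The rotation number of the linearized flow in the frame $(e,ie)$, measured in full turns, is $\rho(\gamma)\in\R$. For simple $\gamma$, the rotation number in the Seifert framing is $\theta(\gamma)\in\rho(\gamma)+\Z$. The orbit is irrationally elliptic exactly when $\rho(\gamma)$ is irrational.
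\item An \emph{orbit set} is a finite sum of simple closed orbits with positive integer coefficients. The action extends linearly.
\item On $\R\times S^3$, the almost complex structure $J$ sends $\partial_s$ to the Reeb field and $e$ to $ie$. The involution $\tau$ acts trivially on $\R$ and is anti-holomorphic.
\item Given $\lambda$, we fix a small neighborhood $\cU$ of $\lambda$ among real forms, bounded in $C^3$, and a number $a_0>0$ such that every closed orbit of every form in $\cU$ has action at least $a_0$.
\end{itemize}
\end{convention}

\begin{lem}\label{lem:perturb}
Suppose that the set of brake orbits of $\lambda$ is finite and nonempty, and that their rotation numbers lie in $\frac1q\Z$ for a positive integer $q$. Let $a_1=1+q\max\cA(\gamma)$, the maximum being taken over the brake orbits. For all $T,\eta>0$, there are nondegenerate real forms $\lambda'$ arbitrarily close to $\lambda$ such that
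\begin{enumerate}
\item $\lambda'$ has a brake orbit of action at most $a_1$;
\item every brake orbit of $\lambda'$ of action at most $T$ has action at most $a_1$, and its rotation number is within $\eta$ of $\frac1q\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
We first check that the usual Sard--Smale proof of generic nondegeneracy works among real forms. A simple closed orbit that is not a brake orbit is disjoint from its image under $\tau$, so $f$ can be varied freely near it. For a brake orbit, take the chord $c$ that covers half of it, and a small ball $V$ around an interior point of $c$ such that $\tau(V)$ misses $c\cup V$. We can vary $f$ freely in $V$ and symmetrically in $\tau(V)$. This moves the endpoint of $c$ in any transverse direction. With $c$ kept fixed, it also varies the linearized flow $G=(g_{ij})\in SL_2(\R)$ along $c$ in any direction. The linearized return map is $d\tau\, G^{-1}\,d\tau\, G$, whose trace is $2+4g_{12}g_{21}$. It therefore has a root of unity as an eigenvalue only when $G$ lies in a countable union of submanifolds of positive codimension. The condition $\varphi^t(x)\in\Lambda$ already imposes two equations on the two variables $(x,t)\in\Lambda\times\R$, so this does not happen for generic $f$.

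To arrange (1), first make one brake orbit nondegenerate by a small variation that keeps it closed. It persists under further small real perturbations, and its continuation is $\tau$-invariant because it is unique.

Property (2) holds for every real form close enough to $\lambda$. Let $\lambda_n\to\lambda$, and let $\gamma_n$ be a brake orbit of $\lambda_n$ of action at most $T$. A subsequence converges to the $m$-fold cover of a brake orbit $\gamma$ of $\lambda$, and then $\rho(\gamma_n)\to m\rho(\gamma)\in\frac1q\Z$. It remains to show that $m\le q$, for which we use the argument of Shub and Sullivan \cite{SS}. Let $Q_n$ be the $q$-th power of the return map of $\lambda_n$ on a disk transverse to $\gamma$, and let $x_n$ be a point of $\gamma_n$ on this disk. Let $Q$ be the $q$-th power of the linearized return map of $\gamma$. Its eigenvalues are positive, because $q\rho(\gamma)\in\Z$. We have
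\[
0=Q_n^m(x_n)-x_n=\sum_{j=0}^{m-1}\bigl(Q_n^j(Q_n(x_n))-Q_n^j(x_n)\bigr)=\Bigl(\sum_{j=0}^{m-1}Q^j+o(1)\Bigr)\bigl(Q_n(x_n)-x_n\bigr).
\]
The matrix $\sum_jQ^j$ is invertible. Hence $Q_n(x_n)=x_n$ for large $n$, and $m$ divides $q$.
\end{proof}

\subsection{Real curves in the symplectization}
In this subsection, the contact form is real and nondegenerate unless stated otherwise.

\begin{defn}
A \emph{curve} $C$ is the image of a somewhere injective finite energy $J$-holomorphic map $v\colon\Sigma\to\R\times S^3$, where $\Sigma$ is a connected punctured Riemann surface. We put $\chi(C)=\chi(\Sigma)$. A \emph{current} is a finite sum of curves with positive integer coefficients. It goes \emph{from $\alpha$ to $\beta$} if its positive and negative ends add up to the orbit sets $\alpha$ and $\beta$, and its \emph{area} is then $\int d\lambda=\cA(\alpha)-\cA(\beta)\ge0$. A curve or current is \emph{real} if it is $\tau$-invariant.
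\end{defn}

The domain of a real curve has a unique anti-holomorphic involution $\iota$ with $v\iota=\tau v$. We call an end \emph{real} if $\iota$ fixes its puncture. A real end is asymptotic to a cover of a brake orbit. The other ends come in pairs of the same sign.

Let $p\in\Lambda$ be a base point that lies on none of the asymptotic orbits of $C$. For small $\delta>0$, the strip
\[
D_p=\R\times\{\varphi^t(p):|t|\le\delta\}
\]
is holomorphic and $\tau$-invariant, and its fixed set is $\R\times\{p\}$. It meets $C$ in finitely many points. We write $n_p(C)$ for the sum of the local intersection numbers of $C$ and $D_p$ at points of $\R\times\{p\}$, and extend $n_p$ linearly to currents. Note that $n_p(\tau C)=n_p(C)$.

We will use the following elementary fact twice. If $h\colon S^1\to\C\setminus\{0\}$ is continuous and $h(\bar z)=\overline{h(z)}$, then
\begin{equation}\label{eq:parity}
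\operatorname{sign}\bigl(h(1)h(-1)\bigr)=(-1)^{\deg h}.
\end{equation}
Indeed, the argument of $h$ changes by $\pi\deg h$ along each half of the circle.

\begin{lem}\label{lem:odd}
Let $C$ be a real curve with $n_p(C)$ odd. If $C$ has no real end, then it meets $\R\times\gamma$ for every brake orbit $\gamma$.
\end{lem}

\begin{proof}
Since there is no real end, the fixed set $\Sigma^\iota$ is a closed $1$-manifold, and $v$ induces a map $\Sigma^\iota\to\Lambda$. An equivariant flow box at $p$ gives a projection $\pi$ from a neighborhood of $\R\times\{p\}$ to $\C$ that intertwines $\tau$ with conjugation and cuts out $D_p$. Then $n_p(C)$ is the sum of the local degrees of $\pi v$ at the points of $v^{-1}(\R\times\{p\})$. The points outside $\Sigma^\iota$ contribute in equal pairs. By \eqref{eq:parity}, a point of $\Sigma^\iota$ has odd local degree exactly when $\pi v|_{\Sigma^\iota}$ changes sign there. So $\Sigma^\iota\to\Lambda$ has odd degree and is surjective. Every brake orbit meets $\Lambda$, and the lemma follows.
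\end{proof}

\begin{lem}\label{lem:gap}
Let $\lambda$ be a real form, possibly degenerate, and let $p\in\Lambda$ lie on no brake orbit of $\lambda$. For every $A>0$, there are $\varepsilon\in(0,1)$ and a neighborhood of $\lambda$ with the following property. For a nondegenerate form in this neighborhood, every curve that meets $\R\times\{p\}$ and whose positive ends have total action at most $A$ has area at least $\varepsilon$.
\end{lem}

\begin{proof}
Otherwise, there are forms $\lambda_n\to\lambda$ and such curves $C_n$ with areas tending to zero. Translate $C_n$ so that it contains $(0,p)$. The integral of $ds\wedge\lambda_n+d\lambda_n$ over $C_n\cap([-S,S]\times S^3)$ is at most $(2S+1)A$. By Gromov compactness for currents \cite[Proposition~3.3]{Taubes2}, a subsequence converges, as currents and as sets on compact regions, to a holomorphic subvariety of locally finite area that contains $(0,p)$. The form $d\lambda$ vanishes on the limit, so the limit is tangent to $\partial_s$ and to the Reeb field. It thus contains the product of $\R$ with the trajectory of $p$. Local finiteness of area forces this trajectory to be closed, so it is a brake orbit, a contradiction.
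\end{proof}

\section{Existence of real curves}\label{sec:existence}

The goal of this section is the following statement. It plays the role of a long nonvanishing tower for the variable $u$ of real Floer theory.

\begin{thm}\label{thm:tower}
There is a constant $\kappa$, depending only on $\cU$, with the following property. Let $\lambda'\in\cU$ be nondegenerate, let $d\ge1$ be an integer, and put $T=\kappa d$. Let $p\in\Lambda$ lie on no closed orbit of $\lambda'$ of action at most $T$. Then there are orbit sets $\alpha_0,\dots,\alpha_M$ of action at most $T$, and real currents $\cC^j$ from $\alpha_j$ to $\alpha_{j-1}$, such that
\begin{enumerate}
\item $n_p(\cC^j)$ is odd for at least $N=d(d+3)/2$ values of $j$;
\item $\sum_j\sum_{C}\max\{0,-\chi(C)\}\le d^2+2d+T/a_0$, where the inner sum runs over the distinct curves in $\cC^j$.
\end{enumerate}
\end{thm}

\subsection{Real curves in the projective plane}
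Let $\omega$ be a multiple of the Fubini--Study form on $\CP^2$. Call an $\omega$-compatible almost complex structure \emph{real} if $\tau$ is anti-holomorphic for it. The compatible structure associated to a $\tau$-invariant metric is real, so real structures form a connected space, and a real structure given near a closed invariant set extends.

The next proposition is a pseudoholomorphic version of the polynomial ham sandwich theorem of Stone and Tukey \cite{ST}. For the standard complex structure, $\sg$ is the sign of a real polynomial defining the curve.

\begin{prop}\label{prop:ham}
Let $J$ be real. Let $D\cong[0,R]\times[-\delta,\delta]$ be an embedded holomorphic rectangle on which $\tau$ acts by $(s,t)\mapsto(s,-t)$, and let $I_1,\dots,I_N\subset[0,R]$ be intervals, where $N=d(d+3)/2$. Then there is a $\tau$-invariant closed holomorphic current $\cC$ of degree $d$ with the following property. If $\cC$ meets $D$ in a finite set, then there is a locally constant function
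\[
\sg\colon\{s\in[0,R]:(s,0)\notin\cC\}\to\{\pm1\}
\]
such that
\begin{enumerate}
\item $\int_{I_i}\sg(s)\,ds=0$ for every $i$;
\item $\sg(s)\sg(s')=(-1)^{\cC\cdot D'}$ whenever $D'=[s,s']\times[-\delta',\delta']\subset D$ has boundary disjoint from $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E=\mathcal O(d)$, with its standard metric and its antilinear involution covering $\tau$. Taubes's form of the Seiberg--Witten equations concerns a unitary connection $B$ on $E$ and sections $\phi$ of $E$ and $\psi$ of $\Lambda^{0,2}\otimes E$. Up to positive normalizing constants, the equations are
\[
\bar\partial_B\phi+\bar\partial_B^*\psi=0,\qquad F_B^{0,2}=r\,\bar\phi\psi,\qquad i\langle F_B,\omega\rangle=r\,(1-|\phi|^2+|\psi|^2).
\]
For real $J$, they are preserved by the involution that $\tau$ induces on configurations. As in \cite{TW}, we restrict to invariant configurations and invariant equations. We impose the Coulomb gauge relative to an invariant connection. Since $H^1(\CP^2)=0$, the remaining gauge group is $\{\pm1\}$.

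Join the standard structure $J_0$ to $J_1=J$ through real structures $J_t$, and fix a large $r$. Integrating the third equation shows that no solution has $\phi=0$. The quotient of the space of irreducible invariant configurations by $\pm1$ is a Hilbert manifold, and its double cover defines a class $u\in H^1(\,\cdot\,;\F)$. The equations give a path of Fredholm sections over this quotient. Their zero sets $\cM_t$ form a compact family, by the usual compactness theorem.

For the K\"ahler structure $J_0$, the ordinary moduli space is the space $\mathbb P(H^0(E))=\CP^N$ of divisors of degree $d$, and it is regular because $H^1(E)$, $H^2(E)$ and $H^2(\mathcal O)$ vanish; see \cite{FM}. In Coulomb gauge, the solutions form a circle bundle over $\CP^N$. The involution covers conjugation and reflects each fiber over $\RP^N$. Thus $\cM_0=\RP^N$. It is regular, because the invariant part of a surjective equivariant operator is surjective. Evaluating $\phi$ at a point of $\RP^2$ gives a section of the real line bundle with class $u$ that vanishes transversely along a hyperplane. Hence
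\[
\langle u^N,[\cM_0]\rangle=1.
\]

Choose a unitary trivialization of $E|_D$ compatible with the involutions. In it, an invariant $\phi$ satisfies $\phi(s,-t)=\overline{\phi(s,t)}$. The $N$ real numbers
\[
\int_{I_i}\phi(s,0)\,ds
\]
change sign under $-1$, so they are sections of the line bundle with class $u$. If they had no common zero on $\cM_1$, then $u^N$ would vanish on a neighborhood of $\cM_1$. A small generic finite rank perturbation of the path of Fredholm sections would give a compact cobordism from $\cM_0$ to a closed manifold in that neighborhood, contradicting the displayed equality. So for every large $r$, there is an invariant solution $(B_r,\phi_r,\psi_r)$ for $J$ at which all $N$ integrals vanish.

We now apply Taubes's theorem \cite[Theorem~1.3 and Sections~2--5]{Taubes}. It gives a sequence $r\to\infty$ and a holomorphic current $\cC$ of degree $d$ with the following properties. The forms $\frac{i}{2\pi}F_{B_r}$ converge to $\cC$ as currents. The functions $|\phi_r|$ are uniformly bounded and tend to $1$ uniformly on compact sets disjoint from $\cC$. Finally, if the boundary of a disk misses $\cC$, then for large $r$ the degree of $\phi_r$ along that boundary is the intersection number of the disk with $\cC$.

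The current $\cC$ is $\tau$-invariant because the solutions are. Suppose it meets $D$ in a finite set. Along a further subsequence, the real functions $\phi_r(s,0)$ converge away from this set to a locally constant function $\sg$ with values $\pm1$. Then (1) follows from bounded convergence, and (2) follows from \eqref{eq:parity}.
\end{proof}

\subsection{Stretching the neck}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Identify the complement of the line at infinity $H\subset\CP^2$ equivariantly with a round symplectic ball. Scale $\omega$ so that for every $\lambda'\in\cU$, this ball contains the corresponding hypersurface together with its collar $([-1,1]\times S^3,d(e^s\lambda'))$. Let $\kappa$ be the area of a line.

Extend the almost complex structure of Convention~\ref{conv} from the collar to a real structure on $\CP^2$ that is standard near $H$. Cut along $\{0\}\times S^3$ and insert a neck $[0,R_n]\times S^3$, where $R_n\to\infty$. Compressing $[-1,R_n]$ onto $[-1,0]$ identifies the result equivariantly with $\CP^2$ and gives a real $\omega$-compatible structure $J_n$. Apply Proposition~\ref{prop:ham} to $J_n$, the part of $D_p$ over $[0,R_n]$, and the division of $[0,R_n]$ into $N$ equal intervals $I_i$. Let $\cC_n$ be the resulting current.

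The integral of $\lambda'$ over the slice of $\cC_n$ at a regular height $s$ is nondecreasing in $s$. By Stokes's theorem, the symplectic area of $\cC_n$ in the outer half of the collar is at least $e-1$ times this integral, for any $s\in[0,R_n]$. So all these integrals are at most $T=\kappa d$.

The irreducible components of $\cC_n$ have degrees $d_a$ with $\sum d_a\le d$, and genera $g_a$ with $2g_a-2\le d_a(d_a-3)$ by adjunction. We may assume that these numbers and the multiplicities do not depend on $n$. By SFT compactness \cite[Theorem~10.3]{BEHWZ}, a subsequence of the normalizations converges to a stable holomorphic building. It has a bottom level in the completed inside, a top level in the completed outside, and $M$ levels in $\R\times S^3$. Restoring the multiplicities, we obtain currents $\cC^j$ from $\alpha_j$ to $\alpha_{j-1}$, with $\cA(\alpha_j)\le T$, and heights
\[
0=s_n^0<s_n^1<\dots<s_n^M<s_n^{M+1}=R_n
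\]
whose differences tend to infinity. The translate of $\cC_n$ by $-s^j_n$ converges to $\cC^j$. Moreover, for every neighborhood $V$ of the orbits in the $\alpha_j$, there is an $S$ such that for large $n$, the part of $\cC_n$ over each \emph{gap} $[s_n^j+S,\,s_n^{j+1}-S]$ lies in $\R\times V$. Each $\cC^j$ is real, because translations commute with $\tau$.

We prove (1). Choose $V$ so that $\R\times V$ misses $D_p$. Then $\cC_n$ misses $D_p$ over the gaps, so by unique continuation it meets $D_p$ in a finite set. Hence the function $\sg$ is defined, and it is constant on each gap. The complement of the gaps has bounded length, while the length of $I_i$ tends to infinity. Since $\sg$ has integral zero on $I_i$, for large $n$ there are two consecutive gaps that both meet $I_i$ and carry opposite signs. Let $s_n^j$ be the height between them. Choose $\delta'$ so small that the limit currents meet the strip $\{|t|\le\delta'\}\subset D_p$ only along $\R\times\{p\}$. For the rectangle $D'=[s^j_n-S,s^j_n+S]\times[-\delta',\delta']$ and large $n$, we have $\cC_n\cdot D'=n_p(\cC^j)$. This number is odd by Proposition~\ref{prop:ham}(2). Since $s_n^j$ lies in the interior of $I_i$, different $i$ give different $j$.

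We prove (2). Consider the components of the domain of the building, with punctures and nodes removed. Their values of $-\chi$ add up to $\sum(2g_a-2)\le d^2$. By stability, a component with $\chi>0$ is nonconstant, and we bound the number of these as follows.
\begin{itemize}
\item A nonconstant component in the top level meets $H$, since otherwise it would lie in an exact cobordism and have no positive end. By positivity of intersections, there are at most $d$ such components, and each has $\chi\le2$.
\item In any other level, a nonconstant component with $\chi>0$ is a plane with a positive end. The actions of these planes add up to at most $\cA(\alpha_0)+\sum_j(\cA(\alpha_j)-\cA(\alpha_{j-1}))\le T$, so there are at most $T/a_0$ of them.
\end{itemize}
The components with $\chi<0$ therefore have total $-\chi$ at most $d^2+2d+T/a_0$. Each curve $C$ in $\cC^j$ is covered by a component of level $j$. If $\chi(C)<0$, that component has Euler characteristic at most $\chi(C)$ by the Riemann--Hurwitz formula. This proves (2).
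\end{proof}

\section{The linking filtration and its basic properties}\label{sec:linking}

\begin{defn}
For distinct simple closed orbits, $\lk(\gamma,\gamma')$ is their linking number. We set $\lk(\gamma,\gamma)=\theta(\gamma)$ and extend bilinearly to orbit sets. For currents $\cC$ from $\alpha$ to $\beta$ and $\cC'$ from $\alpha'$ to $\beta'$, we define
\[
\langle\cC,\cC'\rangle=\lk(\alpha,\alpha')-\lk(\beta,\beta').
\]
\end{defn}

When $\gamma$ is a brake orbit, $\lk(\,\cdot\,,\gamma)$ is our counterpart of the real Alexander grading, and $\langle\cC,\R\times\gamma\rangle$ is the amount by which $\cC$ lowers it. We need an upper bound on $\lk$ and a lower bound on the pairing.

\subsection{A bound in terms of action}

\begin{lem}\label{lem:bound}
There is a constant $K$ such that $|\lk(\alpha,\beta)|\le K\cA(\alpha)\cA(\beta)$ for all orbit sets $\alpha,\beta$ of any form in $\cU$.
\end{lem}

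\begin{proof}
Estimates of this kind are standard in the theory of asymptotic linking numbers. We give a proof in order to have a uniform constant. By \cite{DG,Kuperberg}, disjoint loops $x,y$ in $S^3$ have linking number
\[
\iint\Phi(\dist(x,y))\,\det(x,\dot x,y,\dot y)\,ds\,dt
\]
for a function $\Phi$ with $\Phi(r)=O(r^{-3})$. Let $X$ be the Reeb field, and let $x,y$ be distinct simple orbits. All implied constants below depend only on $\cU$.

Fix a point $x$ on the first orbit and a time interval of small fixed length on the second. Say the distance from $x$ to $y(t)$ has its minimum $\mu>0$ on this interval at $t=0$. Then $\dist(x,y(t))$ is bounded below by a constant times $\mu+|t|$, and
\[
y(t)-x=tX(x)+O(\mu+t^2),\qquad \dot y(t)-X(x)=O(\mu+|t|).
\]
The determinant equals $\det(x,X(x),y-x-tX(x),\dot y-X(x))$. So the integrand is
\[
O\Bigl(\frac{\mu+t^2}{(\mu+|t|)^2}\Bigr)=O\Bigl(1+\frac{\mu}{(\mu+|t|)^2}\Bigr),
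\]
and its integral over the interval is bounded independently of $\mu$. Since actions are at least $a_0$, this proves the bound for distinct simple orbits.

To bound $\theta(\gamma)$, take a unit section of $\xi$ along $\gamma$ that makes $\lfloor\rho(\gamma)\rfloor$ turns at constant speed in the frame $(e,ie)$. Its derivative is $O(1)$, because $\rho(\gamma)=O(\cA(\gamma))$. Let $y$ be the push-off of $\gamma$ by a very small distance $\eta$ in this direction. Then $\dot y=X(y)+O(\eta)$, and $y$ stays at distance at least $\eta/2$ from $\gamma$. So $\eta\le2\mu$ in the estimates above, and they still hold. As $|\theta(\gamma)-\lk(\gamma,y)|<1$, we get $\theta(\gamma)=O(\cA(\gamma)^2)$. The lemma follows by bilinearity.
\end{proof}

\subsection{Positivity}
Assume that the contact form is nondegenerate. We recall the asymptotics of a curve that is not a trivial cylinder $\R\times\gamma$, from \cite{HWZ,Sie1} and \cite[Section~5.1]{HutNotes}. We state them for positive ends; for negative ends, the inequalities are reversed. All winding numbers and writhes are taken in the Seifert framing.

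An end at the $k$-fold cover of a simple orbit $\gamma$ is the graph of a normal vector field $W(s,t)$, with $t\in\R/k\Z$. For large $s$, its slice is a braid $\zeta$ around $\gamma$.
\begin{enumerate}
\item[(A1)] The field $W$, and each difference $W(s,t+j)-W(s,t)$ with $0<j<k$, has the form $e^{-\nu s}(h(t)+o(1))$, also after differentiation. Here $\nu>0$, and $h$ is a nowhere vanishing eigenfunction of the asymptotic operator. Faster decay gives a smaller or equal winding number. The eigenfunctions with a given winding number span a $2$-dimensional space.
\item[(A2)] The winding number $w$ of $W$ satisfies $w\le k\theta(\gamma)$.
\item[(A3)] Two distinct ends at covers of $\gamma$, with data $(k,w)$ and $(k',w')$, satisfy
\[
\lk(\zeta,\zeta')\le\max\{kw',k'w\}\le kk'\theta(\gamma).
\]
\end{enumerate}
We define the \emph{defect} of an end of either sign to be
\[
k\,|k\theta(\gamma)-w|+\gcd(k,w)-1\ \ge\ 0.
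\]

\begin{prop}\label{prop:positive}
Let $C$ and $C'$ be curves.
\begin{enumerate}
\item If $C\ne C'$, then $\langle C,C'\rangle$ is at least the number of points of $C\cap C'$.
\item If $C$ is a trivial cylinder, then $\langle C,C\rangle=0$. Otherwise, $\langle C,C\rangle$ is at least the sum of the defects of the ends of $C$.
\end{enumerate}
In particular, the pairing of any two curves is nonnegative.
\end{prop}

\begin{proof}
For (1), truncate both curves to $[-S,S]\times S^3$ with $S$ large. Their intersection number is the linking number of the top slices minus that of the bottom slices. A pair of ends at different simple orbits $\gamma,\gamma'$ contributes $kk'\lk(\gamma,\gamma')$ to such a linking number. A pair of positive ends at the same simple orbit contributes at most $kk'\theta(\gamma)$. This is (A3), or (A2) if one curve is a trivial cylinder. For negative ends, the inequality is reversed. So the intersection number is at most $\langle C,C'\rangle$, and (1) follows from positivity of intersections.

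The first claim in (2) is immediate. For the second, we show that a positive end satisfies
\begin{equation}\label{eq:writhe}
\wri(\zeta)\le(k-1)w-(g-1),\qquad g=\gcd(k,w).
\end{equation}
This refined writhe bound is due to Siefring \cite{Sie2}, and we recall the proof. The writhe is the sum of the winding numbers of the differences $W(s,t+j)-W(s,t)$ for $0<j<k$. Each difference decays at least as fast as $W$, so it winds at most $w$ times. Now let $j$ be one of the $g-1$ multiples of $k/g$, and suppose that the leading eigenfunction $h$ of the difference winds exactly $w$ times. By the dimension count in (A1), $h$ is pulled back from the $(k/g)$-fold cover of $\gamma$, so $h(t+j)=h(t)$. The sum of the difference over the $g$ shifts of $t$ by $0,j,\dots,(g-1)j$ then has leading term $ge^{-\nu s}h\ne0$. But this sum telescopes to zero. So these $g-1$ differences wind at most $w-1$ times, which proves \eqref{eq:writhe}.

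Fix a large $S$, and let $C'$ be a very small translate of $C$ in the $s$-direction. We repeat the computation of (1) for the truncations of $C$ and $C'$. A pair of different ends is estimated as before. The slice of an end and the slice of its own translate differ by a push-off in the direction $\partial_sW$, which winds $w$ times. For a positive end, their linking number is therefore
\[
\wri(\zeta)+w\ \le\ kw-(g-1)\ =\ k^2\theta(\gamma)-\text{defect}.
\]
For a negative end, it is likewise at least $k^2\theta(\gamma)+\text{defect}$. Since the intersection number of the truncations is nonnegative, (2) follows.
\end{proof}

\section{Rotation numbers of brake orbits}\label{sec:rotation}

\subsection{The first irrationally elliptic orbit}

\begin{thm}\label{thm:first}
If a real form $\lambda$ has finitely many brake orbits, then one of them has irrational rotation number.
\end{thm}

\begin{proof}
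There is at least one brake orbit by \cite{Rabinowitz}. Suppose that all brake orbits have rotation number in $\frac1q\Z$. Fix a point $p\in\Lambda$ that lies on none of them. Let $a_1$, $\kappa$ and $K$ be given by Lemma~\ref{lem:perturb}, Theorem~\ref{thm:tower} and Lemma~\ref{lem:bound}. Put
\[
k_0=2q(24K\kappa^2+1),\qquad A=4k_0a_1+1,
\]
and let $\varepsilon$ be given by Lemma~\ref{lem:gap} for this $A$.

Now take a large integer $d$, and put $T=\kappa d$. None of the constants above depends on $d$. Choose $\lambda'\in\cU$ by Lemma~\ref{lem:perturb} with $\eta=a_0/(2qT)$. We take it so close to $\lambda$ that Lemma~\ref{lem:gap} applies and that $p$ lies on no closed orbit of $\lambda'$ of action at most $T$. Let $\gamma$ be a brake orbit of $\lambda'$ of action at most $a_1$.

Take the currents $\cC^j$ of Theorem~\ref{thm:tower}. The nonreal curves in $\cC^j$ come in pairs with equal multiplicity and equal $n_p$. So whenever $n_p(\cC^j)$ is odd, we can mark one real curve in $\cC^j$ with odd $n_p$. This gives at least $d^2/2$ marked curves, one in each of as many levels. Each meets $\R\times\{p\}$, so none is a trivial cylinder. We discard three kinds of marked curves.

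\emph{Curves with no real end.} By Lemma~\ref{lem:odd} and Proposition~\ref{prop:positive}, a level containing such a curve has $\langle\cC^j,\R\times\gamma\rangle\ge1$, and every level has $\langle\cC^j,\R\times\gamma\rangle\ge0$. Since
\[
\sum_j\langle\cC^j,\R\times\gamma\rangle=\lk(\alpha_M,\gamma)-\lk(\alpha_0,\gamma)\le2KTa_1,
\]
there are at most $2KTa_1$ curves of this kind.

\emph{Curves of area at least $\varepsilon$.} The areas of the levels add up to at most $T$, so there are at most $T/\varepsilon$ of these.

\emph{Curves with an end of multiplicity $k>k_0$ at a brake orbit $\gamma'$.} Let $w$ be the winding number of this end, and choose $\theta_0\in\frac1q\Z$ within $\eta$ of $\theta(\gamma')$. Since $k\le T/a_0$, we have $|k\theta(\gamma')-k\theta_0|\le1/(2q)$. If $w\ne k\theta_0$, then $|k\theta(\gamma')-w|\ge1/(2q)$. If $w=k\theta_0$, then $\gcd(k,w)\ge k/q$. In both cases, the defect of the end is at least $k/(2q)-1\ge24K\kappa^2$. By Proposition~\ref{prop:positive}, the level containing this curve has $\langle\cC^j,\cC^j\rangle\ge24K\kappa^2$, and every level has $\langle\cC^j,\cC^j\rangle\ge0$. Since
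\[
\sum_j\langle\cC^j,\cC^j\rangle=\lk(\alpha_M,\alpha_M)-\lk(\alpha_0,\alpha_0)\le2K\kappa^2d^2,
\]
there are at most $d^2/12$ curves of this kind.

We claim that every remaining marked curve $C$ has at least five ends. Suppose it has at most four. It has a real end, and each real end has action at most $k_0a_1$. The nonreal ends come in pairs, so there is at most one such pair, and its two members have the same sign. Hence either all positive ends or all negative ends are real, and the total action on that side is at most $4k_0a_1$. The area of $C$ is less than $\varepsilon<1$, so the positive ends have total action at most $A$. This contradicts Lemma~\ref{lem:gap} and proves the claim.

Each remaining curve thus has $-\chi(C)\ge3$, and Theorem~\ref{thm:tower}(2) gives
\[
3\Bigl(\frac{d^2}{2}-\frac{d^2}{12}-2K\kappa a_1d-\frac{\kappa d}{\varepsilon}\Bigr)\le d^2+2d+\frac{\kappa d}{a_0}.
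\]
The left side is $\frac54d^2-O(d)$, so this fails for large $d$.
\end{proof}

\subsection{Counting chords}
From now on, $\lambda$ is a real form with finitely many brake orbits. For each brake orbit $\gamma$, each of the two points $x\in\gamma\cap\Lambda$ and each $k\ge1$, there is a chord $c_{x,k}$ that starts at $x$ and has length $k\cA(\gamma)/2$. These are all the chords, and they are isolated.

For a chord $c$, let $\Theta(c)$ be the total angle through which the linearized flow along $c$ turns $T\Lambda$, in the frame $(e,ie)$. The chord is \emph{nondegenerate} if $\Theta(c)\notin\pi\Z$. Let $\epsilon(c)\in\{0,\pm1\}$ be the local intersection number at $c$ of $\Lambda$ with the surface $\Lambda\times\R\to S^3$, $(y,t)\mapsto\varphi^t(y)$. We fix the overall sign so that $\epsilon(c)=(-1)^{\lfloor\Theta(c)/\pi\rfloor}$ for nondegenerate chords.

\begin{lem}\label{lem:angle}
Let $c=c_{x,k}$ run along a brake orbit with rotation number $\rho$.
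\begin{enumerate}
\item We have $|\Theta(c)/\pi-k\rho|<1$. If $k\rho\notin\Z$, then $c$ is nondegenerate and $\lfloor\Theta(c)/\pi\rfloor=\lfloor k\rho\rfloor$.
\item If $\rho\in\frac1q\Z$, then $\epsilon(c_{x,k+2q})=\epsilon(c_{x,k})$ for all large $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The linearized flow along $c$ acts on angles by an increasing map $h\colon\R\to\R$ that commutes with translation by $\pi$, and $h(0)=\Theta=\Theta(c)$. Following $c$ and then its mirror image covers the orbit $k$ times. So the map $F(y)=-h^{-1}(-h(y))$ has translation number $2\pi k\rho$. If $\Theta=j\pi$, then $F(0)=2j\pi$ and $k\rho=j$. If $j\pi<\Theta<(j+1)\pi$, then
\[
h(-(2j+2)\pi)<-\Theta<h(-2j\pi).
\]
Hence $2j\pi<F(0)<(2j+2)\pi$ and $j\le k\rho\le j+1$.

(2) Take a small disk transverse to the flow at $x$ that contains an arc of $\Lambda$, and let $P$ be the return map. For $k\ge0$, let $\Gamma_k$ be the germ at $x$ of the set of points in the disk that reach $\Lambda$ at a time close to $k\cA(\gamma)/2$. This is a smooth curve, oriented by $\Lambda$, and $\Gamma_{k+2}=P^{-1}(\Gamma_k)$. Up to a sign independent of $k$, the number $\epsilon(c_{x,k})$ is the local intersection number of $\Gamma_0$ and $\Gamma_k$. It is determined by the sides of $\Gamma_0$ on which the two half-branches of $\Gamma_k$ lie.

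A point on two different $\Gamma_k$ lies on a brake orbit, so these germs meet pairwise only at $x$. The lifts of their half-branches to the universal cover of the punctured disk are therefore totally ordered. The derivative of $P^{-q}$ at $x$ has a positive eigenvalue. Choose the lift of $P^{-q}$ that fixes the lifts of a corresponding eigendirection. This lift preserves the order, and its iterates move tangent directions by a bounded angle. So the iterates of a half-branch form a monotone sequence that passes only finitely many lifts of half-branches of $\Gamma_0$. They eventually stay on one side of $\Gamma_0$, which proves (2).
\end{proof}

\begin{lem}\label{lem:wrapped}
There is an acyclic $\Z$-graded chain complex over $\F$ with a basis consisting of one distinguished element and one element for each chord $c$ with $\epsilon(c)\ne0$. The degree of the latter satisfies
\[
\deg(c)=\Theta(c)/\pi+O(1),\qquad(-1)^{\deg(c)}=\epsilon(c).
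\]
\end{lem}

\begin{proof}
Let $\Omega\subset\C^2$ be the domain bounded by $Y$. We use the wrapped Floer homology of the Lagrangian disk $\Omega\cap\R^2$, as in \cite{AS,Ritter,KKK}. It vanishes, since it is a module over the symplectic cohomology of $\C^2$, which is zero \cite{Ritter}. It is computed by a Hamiltonian with one constant chord inside $\Omega$ that is radial and strictly convex outside, with unbounded slope. The other Hamiltonian chords correspond to the Reeb chords. When these are nondegenerate, they generate the complex together with the constant chord. After fixing the overall sign and shift of the grading, a nondegenerate chord has degree equal to its Maslov index $\lfloor\Theta(c)/\pi\rfloor$.

We treat degenerate chords by the usual local perturbation. A chord is an isolated intersection point of $\R^2$ with its image under the time-one map, and the two tangent planes there share at most a line. In a Darboux chart, one Lagrangian is the zero section and the other is the graph of $dG$. By the splitting lemma, we may take $G(y_1,y_2)=\pm y_1^2+G_0(y_2)$, where $G_0$ has an isolated critical point. If $\epsilon(c)\ne0$, this point is a local extremum, and a $C^1$-small local change of $G_0$ makes it nondegenerate without creating other critical points. If $\epsilon(c)=0$, such a change removes it. We realize these changes by small time-dependent perturbations of the Hamiltonian near the chords. The set of chord lengths is discrete, so this leaves unperturbed radial levels between them, where the maximum principle applies. The resulting complex computes the same homology. Each surviving generator has intersection sign $\epsilon(c)$, and its degree is within a bounded distance of $\Theta(c)/\pi$.
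\end{proof}

\subsection{Proof of the main theorem}
The last ingredient is a theorem of Kesten \cite{Kesten}. Let $\vartheta$ be irrational and $0<b<1$. Then
\[
\#\{1\le k\le m:k\vartheta\bmod1\in[0,b)\}-mb
\]
is bounded in $m$ if and only if $b\in\Z+\Z\vartheta$. Taking $\vartheta=\rho/2$ and $b=1/2$, we see that for irrational $\rho$ the sums
\[
S_\rho(m)=\sum_{k=1}^m(-1)^{\lfloor k\rho\rfloor}
\]
are unbounded. They are $o(m)$ by equidistribution.

\begin{proof}[Proof of Theorems~\ref{thm:two} and~\ref{thm:main}]
It is enough to prove Theorem~\ref{thm:main}. Suppose that there are finitely many brake orbits and that at most one is irrationally elliptic. By Theorem~\ref{thm:first}, exactly one is. Call its rotation number $\rho$. We assume $\rho>0$; if $\rho<0$, the same argument applies to very negative degrees.

Let $(C_*,\partial)$ be the complex of Lemma~\ref{lem:wrapped}. By Lemma~\ref{lem:angle}(1), a generator $c_{x,k}$ on the orbit $\gamma$ has degree $k\rho(\gamma)+O(1)$. So there is an $i_0$ such that in degrees $i\ge i_0$, only orbits with positive rotation number contribute, and $\dim C_i$ is bounded independently of $i$. Since the complex is acyclic,
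\[
E(j)=\sum_{i=i_0}^{j}(-1)^i\dim C_i=(-1)^{i_0}\dim\partial C_{i_0}+(-1)^j\dim\partial C_{j+1}
\]
is a bounded function of $j$.

On the other hand, a point $x\in\gamma\cap\Lambda$ with $\rho(\gamma)>0$ contributes
\[
\sum_{1\le k\le j/\rho(\gamma)}\epsilon(c_{x,k})+O(1)
\]
to $E(j)$. If $\rho(\gamma)$ is rational, this is a linear function of $j$ plus $O(1)$, by Lemma~\ref{lem:angle}(2). For each of the two points on the irrational orbit, it is $S_\rho(\lfloor j/\rho\rfloor)+O(1)$, by Lemma~\ref{lem:angle}(1). As $E$ is bounded and the numbers $\lfloor j/\rho\rfloor$ have bounded gaps, we get $S_\rho(m)=bm+O(1)$ for some constant $b$. Equidistribution forces $b=0$. Then $S_\rho$ is bounded, contradicting Kesten's theorem.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\begin{example}
If $a/b$ is irrational, the only simple closed orbits on the ellipsoid $\{|z_1|^2/a+|z_2|^2/b=1\}$ are the two coordinate circles. Both are irrationally elliptic brake orbits. So the number two cannot be increased in Theorem~\ref{thm:two} or in Theorem~\ref{thm:main}.
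\end{example}

\begin{example}
Consider the noncompact hypersurface $\{|z_1|^2+x_2^2-y_2^2=1\}$, where $z_2=x_2+iy_2$. It is invariant under conjugation and transverse to the radial vector field, and its fixed set is a circle. The motion in the $z_2$-plane is hyperbolic, so the only simple closed orbit is $\{z_2=0\}$, a hyperbolic brake orbit. Thus compactness of $Y$ is essential, even when $\Lambda$ is compact. Theorem~\ref{thm:first} shows that this model cannot be closed up to a compact invariant star-shaped hypersurface without creating new brake orbits.
\end{example}

The following is immediate from Theorem~\ref{thm:main}. Its first part is a counterpart for brake orbits of a theorem of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL} on Reeb flows with exactly two simple closed orbits.

\begin{cor}
Let $Y$ be as in Theorem~\ref{thm:two}.
\begin{enumerate}
\item If $Y$ has exactly two brake orbits, then both are irrationally elliptic. In particular, they and all their iterates are nondegenerate.
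\item If all brake orbits of $Y$, with at most one exception, are hyperbolic or have a degenerate iterate, then there are infinitely many.
\end{enumerate}
\end{cor}

Finally, the results do not depend on a given embedding in $\C^2$.

\begin{cor}
The conclusions of Theorems~\ref{thm:two} and~\ref{thm:main} hold for every positive tight contact form $\lambda$ on $S^3$ with $\tau^*\lambda=-\lambda$.
\end{cor}

\begin{proof}
Onaran and \"Ozt\"urk \cite{OO} proved that $(S^3,\tau)$ has a unique real tight contact structure up to equivariant isotopy; the corresponding statement for the ball is due to \"Ozt\"urk and Salepci \cite{OS}. Hence there is a diffeomorphism commuting with $\tau$ that pulls $\lambda$ back to $\pm f\lambda_0$, with $f$ positive and $\tau$-invariant. Composing with $\tau$ if necessary makes the sign positive, and the form is then real in the sense of Section~\ref{sec:setup}.
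\end{proof}

\end{document}
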